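\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\Max}{Max}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathbb P}

\begin{document}

\title{Perfect and Hereditary Normality in Compact Convex Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{compact convex set, perfectly normal, hereditarily normal, metrizable, Proper Forcing Axiom}
\subjclass{46A55, 54E35, 54D15, 03E57}

\begin{abstract}
We show that under the Proper Forcing Axiom every hereditarily normal compact convex subset of a locally convex space is metrizable. In particular it is consistent, relative to a supercompact cardinal, that all perfectly normal compact convex sets are metrizable. This settles a problem that goes back to MacGibbon.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

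Buzyakova and Vural proved in \cite{BV} that a paratopological group with a stationary set inside it cannot be hereditarily collectionwise normal. Their idea is to let the algebraic operation carry a product into the space, where a hereditary property can be played against the product as in Kat\v etov's argument \cite{Kat}. A related theorem of Buzyakova \cite{Buz} says that compact subspaces of hereditarily normal topological groups are metrizable. We apply this idea to another operation, that of taking convex combinations, in order to settle the following problem.

\medskip\noindent
{\it Is it consistent that every perfectly normal compact convex subset of a locally convex space is metrizable?}

\medskip\noindent
The problem goes back to MacGibbon \cite{Mac}, who obtained metrizability from a descriptive assumption on the set of extreme points, and it appears in the survey of Gruenhage and Moore \cite{GM}. Lopez-Abad and Todorcevic \cite{LT} forced a nonmetrizable perfectly normal Choquet simplex, so some axiom beyond ZFC is needed. For the larger class of locally connected compacta, Kunen \cite{Kun} showed that Martin's Axiom with $\neg$CH is not enough. He also showed that the Proper Forcing Axiom (PFA) rules out examples of Filippov's type, and left the general case open.

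Our main result is that PFA gives a positive answer to the problem, with no assumption on extreme points and with hereditary normality in place of perfect normality. It follows that under PFA every nonmetrizable compact convex set has an uncountable discrete subspace. The idea of \cite{BV} is used twice. First it reduces hereditary normality to perfect normality. Then the averaging maps $K^n\to K$ let us apply the hereditary Lindel\"of property of $K$ to finite tuples, even though $K^2$ does not have this property. This is what makes our forcing proper. The forcing follows Todorcevic's method of side conditions \cite{Tod}, and the separated sequences defined below are a variation on Tka\v cenko's weakly separated spaces \cite{Tka}.

Our references are \cite{Eng} for topology and \cite{Jech} for proper forcing. A {\it compact convex set} always lies in a Hausdorff locally convex space. A compactum is perfectly normal exactly when it is hereditarily Lindel\"of. PFA asserts that for any $\aleph_1$ dense subsets of a proper poset there is a filter meeting all of them. It is consistent relative to a supercompact cardinal, and we use three of its known consequences.
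\begin{itemize}
\item Perfectly normal compacta are hereditarily separable \cite{Juh}.
\item Compacta without uncountable discrete subspaces are hereditarily Lindel\"of \cite{Sze}.
\item (OCA, \cite{Tod}) An open graph on a separable metrizable space either has an uncountable clique or is a countable union of independent sets.
\end{itemize}
OCA applies to any graph on at most $\aleph_1$ vertices whose edge relation is a countable union of rectangles, since the vertices can be embedded in the Cantor set so that the sides of the rectangles are relatively clopen.

\section{Result}\label{S:Result}

We begin with the reduction to perfect normality, which needs no additional axioms. Kat\v etov's theorem \cite{Kat} states that if $X\times Y$ is hereditarily normal and $Y$ has a countable non-closed subset, then $X$ is perfectly normal.

\begin{lem}\label{lem:cone}
Every hereditarily normal compact convex set $X$ is perfectly normal.
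\end{lem}
\begin{proof}
We may assume that there are $u,v\in X$ and a continuous affine function $\varphi$ with $\varphi(u)<0<\varphi(v)$. Let $L=\{x\in X:\varphi(x)=0\}$. The map $\langle x,t\rangle\mapsto(1-t)x+tv$ is injective on $L\times[0,1/2]$, so it embeds this product in $X$. By Kat\v etov's theorem $L$ is hereditarily Lindel\"of, and hence so is $L\times\mathbb R$.

For $x\in X$ with $\varphi(x)\le0$, let $p(x)$ be the point where the segment $[x,v]$ meets $L$. Then $x\mapsto\langle p(x),\varphi(x)\rangle$ embeds $\{x\in X:\varphi(x)\le0\}$ in $L\times\mathbb R$. The other half of $X$ is treated in the same way, using $u$. Thus $X$ is hereditarily Lindel\"of.
\end{proof}

From here through Lemma \ref{lem:amalgam} we assume PFA and fix a set $K$ with the following property. Our goal is a contradiction.
\begin{description}
\item[(H)] $K\subset[0,1]^{\omega_1}$ is compact, convex and hereditarily Lindel\"of, and for each $\xi<\omega_1$ some two distinct points of $K$ have the same restriction to $\xi$.
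\end{description}
By \cite{Juh}, $K$ is also hereditarily separable. For $x\in K$ and $\xi\le\omega_1$ put
$$F_\xi(x)=\{y\in K: y|\xi=x|\xi\}.$$
A {\it $\xi$-box} is an open subset of $K$ obtained by requiring finitely many coordinates below $\xi$ to lie in open intervals with rational ends. By compactness, every open set containing $F_\xi(x)$ contains a $\xi$-box around $x$.

Let $\A_\xi$ consist of the functions $x\mapsto q+\sum_{i<n}q_ix(\alpha_i)$ on $K$, with $q,q_i$ rational and $\alpha_i<\xi$. Put $\A=\A_{\omega_1}$. A {\it slice} is a set $\{x\in K:f(x)>0\}$ with $f\in\A$. For a continuous $f:K\to\mathbb R$, let $f^\xi(x)$ be the maximum of $f$ on $F_\xi(x)$, and let $\Max_\xi(f,x)$ be the set of points of $F_\xi(x)$ where this maximum is attained. If $f^\xi(x)<q$, then $f<q$ on some $\xi$-box around $x$. In particular $f^\xi$ is upper semicontinuous.

A {\it model} is a countable elementary submodel $M$ of $H(\theta)$ with $K\in M$, where $\theta$ is a fixed large regular cardinal. Its {\it height} is $\delta=M\cap\omega_1$. The boxes in $M$ are exactly the $\delta$-boxes, and $\A\cap M=\A_\delta$.

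\begin{lem}\label{lem:model}
Let $M$ be a model of height $\delta$.
\begin{enumerate}
\item[(a)] If $(O_i)_{i\in I}\in M$ is a family of open sets, then $\bigcup_{i\in I}O_i=\bigcup_{i\in I\cap M}O_i$. If $(x_i)_{i\in I}\in M$ is a family of points, then $\{x_i:i\in I\cap M\}$ is dense in $\{x_i:i\in I\}$.
\item[(b)] If $Z\in M$ is closed in $K$ and $x\in Z$, then $F_\delta(x)\subset Z$. In particular, $F_\delta(u)=\{u\}$ for $u\in K\cap M$.
\item[(c)] $F_\delta(\sum t_jx_j)=\sum t_jF_\delta(x_j)$ for every finite convex combination with rational weights.
\item[(d)] Suppose that $f\in\A$, $|f|\le1$, and $f>q$ on $F_\delta(z)$. Then there is $h\in\A_\delta$ such that $-2\le h\le f$ on $K$ and $h(z)>q$.
\end{enumerate}
\end{lem}
\begin{proof}
In each part of (a), a countable set of indices suffices. Such a set can be found in $M$, and is then a subset of $M$. By (a), the complement of $Z$ is a union of $\delta$-boxes, which gives (b).

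In (c) the inclusion $\supset$ is clear. Let $y\in F_\delta(\sum t_jx_j)$. For any $\delta$-boxes $B_j\ni x_j$, the compact set $\sum t_j\overline{B_j}$ belongs to $M$, so it contains $y$ by (b). The compact sets $\{(u_j)\in\prod\overline{B_j}:\sum t_ju_j=y\}$ are therefore nonempty, and they are directed downward. A point common to all of them has $u_j\in F_\delta(x_j)$ for each $j$.

For (d), let $q_1>q$ be the minimum of $f$ on $F_\delta(z)$. Let $v\in K$ and $t\in[0,1]$. For each rational $s\in[0,t]$ we have $tz+(1-t)v\in sz+(1-s)K$. Applying (c) and letting $s$ tend to $t$, we get
$$f\ge tq_1-(1-t)>tq-2(1-t)\quad\text{on }F_\delta(tz+(1-t)v).$$
Hence, in $\mathbb R^\delta\times\mathbb R$, the closed convex set $\{\langle x|\delta,s\rangle:x\in K,\ s\ge f(x)\}$ misses the convex hull of $\{\langle z|\delta,q\rangle\}\cup\{\langle v|\delta,-2\rangle:v\in K\}$, which is compact. Separate the two sets strictly by a closed hyperplane. Both sets have a point over $z|\delta$, so the hyperplane is the graph of an affine function $h$ of finitely many coordinates below $\delta$. We have $-2<h<f$ on $K$ and $h(z)>q$. A small change makes the coefficients of $h$ rational.
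\end{proof}

The next lemma is our only use of OCA.

\begin{lem}\label{lem:OCA}
Let $(y_\alpha)_{\alpha<\omega_1}$ be points of $K$, let $\xi<\omega_1$, and let $q_0<q_1$. Then
$$T=\{\langle\alpha,f\rangle\in\omega_1\times\A: f^\xi(y_\alpha)>q_1\}$$
is a union of sets $T_n$, $n<\omega$, such that $f^\xi(y_\beta)\ge q_0$ whenever $\langle\alpha,f\rangle$ and $\langle\beta,g\rangle$ lie in the same $T_n$.
\end{lem}
\begin{proof}
For $t=\langle\alpha,f\rangle\in T$ put $f_t=f$ and pick $x_t\in\Max_\xi(f,y_\alpha)$. Write $t\to s$ if $f_t^\xi(x_s)<q_0$. This holds exactly when $f_t<q_0$ on some $\xi$-box containing $x_s$. So the relation $\to$ is a countable union of rectangles, and it is irreflexive. If the lemma fails, OCA gives an uncountable $T^*\subset T$ in which any two distinct elements are related by $\to$ in at least one direction. The points $x_t$, $t\in T^*$, are then distinct.

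Put $\varepsilon=q_1-q_0$. We may assume that $|f_t|\le L$ for all $t\in T^*$, where $L\ge\varepsilon$. Let $\lambda=\varepsilon/(4L)$, $\eta=\lambda\varepsilon/3$, and
$$P=\{\langle t,s\rangle\in T^*\times T^*: f_t^\xi(x_s)<f_t(x_s)+\eta\}.$$
Join $\langle t,s\rangle,\langle t',s'\rangle\in P$ by an edge if either $t\to t'$ and $s'\to s$, or $t'\to t$ and $s\to s'$.

\medskip\noindent
{\it Claim. This graph has an uncountable clique.}

\smallskip\noindent
Otherwise, by OCA, $P$ is a countable union of independent sets $P_n$. The set $\{x:f_t^\xi(x)<f_t(x)+\eta\}$ is a neighborhood of $x_t$. Since $K$ is hereditarily Lindel\"of, for all but countably many $t\in T^*$ it contains $x_s$ for uncountably many $s\in T^*$. So there is $n$ such that, for uncountably many $t$, the set $P_n$ contains pairs $\langle t,s_t^0\rangle$ and $\langle t,s_t^1\rangle$ with $s_t^0\to s_t^1$. For uncountably many of these $t$ the last relation is witnessed by the same rectangle. Choose $t\to t'$ among them. Then $s_{t'}^0\to s_t^1$, so $\langle t,s_t^1\rangle$ and $\langle t',s_{t'}^0\rangle$ are joined. This contradiction proves the claim.

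\medskip
For $p=\langle t,s\rangle$ in the clique put $g_p=f_t+\lambda f_s$, and pick $v_p\in\Max_\xi(g_p,x_t)$ and $w_p\in\Max_\xi(g_p,x_s)$. There are $\xi$-boxes $B_0\ni x_t$ and $B_1\ni x_s$ such that
\begin{gather*}
g_p<g_p(v_p)+\eta\ \text{ on }B_0,\\
g_p<g_p(w_p)+\eta\ \text{ and }\ f_t<f_t(x_s)+\eta\ \text{ on }B_1.
\end{gather*}
Pass to an uncountable part of the clique on which $B_0$ and $B_1$ do not depend on $p$. Let $p'=\langle t',s'\rangle$ be another member of this part. Then $t\to t'$ or $s\to s'$. If $t\to t'$, then
$$g_p(v_{p'})<q_0+\lambda L\le q_1-\lambda L-2\eta<g_p(x_t)-2\eta\le g_p(v_p)-2\eta.$$
If $s\to s'$, then
$$g_p(w_{p'})<f_t(x_s)+\eta+\lambda q_0=f_t(x_s)+\lambda q_1-2\eta<g_p(w_p)-2\eta.$$
In both cases the midpoints $m_p=(v_p+w_p)/2$ satisfy $g_p(m_{p'})<g_p(m_p)-\eta/2$. They form an uncountable discrete subspace of $K$, contrary to (H).
\end{proof}

\begin{lem}\label{lem:pull}
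Let $M$ be a model of height $\delta$ that contains a sequence $(y_\alpha)_{\alpha<\omega_1}$ of points and a sequence $(V_\alpha)_{\alpha<\omega_1}$ of open sets. Suppose that $\xi<\delta$, $\xi\le c<\omega_1$, $f\in\A$, and $\Max_\xi(f,y_c)\subset O$, where $O$ is open. Then
$$V_c\subset\bigcup\{V_d:\xi\le d<\delta,\ \Max_\xi(f,y_d)\subset O\}.$$
\end{lem}
\begin{proof}
By compactness there are rationals $q_0<q_1<f^\xi(y_c)$ and a $\xi$-box $B\ni y_c$ with $B\cap\{f\ge q_0\}\subset O$. Take the sets $T_n$ of Lemma \ref{lem:OCA} in $M$, and fix $n$ with $\langle c,f\rangle\in T_n$. The set
$$I=\{d\ge\xi: y_d\in B\text{ and }\langle d,g\rangle\in T_n\text{ for some }g\}$$
contains $c$. It belongs to $M$, even though $f$ and $O$ may not. For $d\in I$ we have $f^\xi(y_d)\ge q_0$, so $\Max_\xi(f,y_d)\subset O$. Now apply Lemma \ref{lem:model}(a) to $(V_d)_{d\in I}$.
\end{proof}

Call a triple $\langle\xi,z,V\rangle$ {\it admissible} if $\xi<\omega_1$, $V$ is a slice, $z\in V$, and $F_\xi(z)$ has more than one point. Let $\gamma\le\omega_1$. A sequence $(z_\alpha,V_\alpha)_{\alpha<\omega_1}$ is {\it $\gamma$-separated} if each $\langle\alpha,z_\alpha,V_\alpha\rangle$ is admissible and, for all $\alpha<\beta$,
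$$F_\alpha(z_\beta)\subset V_\alpha\quad\Longrightarrow\quad F_\gamma(z_\alpha)\cap V_\alpha\cap V_\beta=\emptyset.$$
For $\gamma=\omega_1$ the conclusion just says that $z_\alpha\notin V_\beta$. Every $\gamma$-separated sequence is $\omega_1$-separated.

\begin{lem}\label{lem:separated}
Let $(z_\alpha,V_\alpha)_{\alpha<\omega_1}$ be an $\omega_1$-separated sequence that belongs to a model $M$ of height $\delta$. If $\alpha,\beta\ge\delta$ and $F_\delta(z_\beta)\subset V_\alpha$, then $F_\delta(z_\alpha)\cap V_\beta=\emptyset$.
\end{lem}
\begin{proof}
There are $\xi<\delta$ and a $\xi$-box $B$ with $z_\beta\in B\subset V_\alpha$. The set $I=\{d\ge\xi:B\subset V_d\}$ belongs to $M$ and contains $\alpha$. If $d\in I\cap M$, then $d<\beta$ and $F_d(z_\beta)\subset B\subset V_d$, so $z_d\notin V_\beta$. By Lemma \ref{lem:model}(a),(b), the closure of $\{z_d:d\in I\}$ misses $V_\beta$ and contains $F_\delta(z_\alpha)$.
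\end{proof}

\begin{lem}\label{lem:reflect}
Let $M$ be a model of height $\delta$, let $\mathcal D\in M$ be a set of admissible triples, and let $\langle\delta,z,V\rangle\in\mathcal D$.
\begin{enumerate}
\item[(a)] There is $\langle\delta',z',V'\rangle\in\mathcal D\cap M$ with $F_{\delta'}(z)\subset V'$.
\item[(b)] If $\gamma<\delta$ or $\gamma=\omega_1$, and there is no $\gamma$-separated sequence, then the triple in {\rm(a)} can be chosen with $F_\gamma(z')\cap V'\cap V\ne\emptyset$.
\item[(c)] If there is no $\omega_1$-separated sequence, then the triple in {\rm(a)} can be chosen with $F_{\delta'}(z')\subset V$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $W\in M$ be the union of the open sets $\{w:F_{\delta'}(w)\subset V'\}$ over all $\langle\delta',z',V'\rangle\in\mathcal D$. By Lemma \ref{lem:model}(a) it is enough to show that $z\in W$. If not, then $V$ meets $K\setminus W$, so $V$ contains a point $u\in(K\setminus W)\cap M$. But $F_\delta(u)=\{u\}\subset V$, which puts $u$ in $W$.

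(b) Say that $\langle\delta',z',V'\rangle$ is {\it linked} to $\langle\xi,w,U\rangle$ if $F_{\delta'}(w)\subset V'$ and $F_\gamma(z')\cap V'\cap U\ne\emptyset$. Suppose that no member of $\mathcal D\cap M$ is linked to $\langle\delta,z,V\rangle$. By elementarity, for every countable $\mathcal D_0\subset\mathcal D$ there are triples in $\mathcal D$, with arbitrarily large first entry, to which no member of $\mathcal D_0$ is linked. Recursively choose $\langle\xi_\alpha,z_\alpha,V_\alpha\rangle\in\mathcal D$ for $\alpha<\omega_1$, with $\xi_\alpha\ge\alpha$, so that no triple is linked to a later one. Since $F_{\xi_\alpha}(w)\subset F_\alpha(w)$ for all $w$, the sequence $(z_\alpha,V_\alpha)$ is $\gamma$-separated, a contradiction.

(c) For a box $B$, let $\mathcal D_B$ consist of those $\langle\xi,w,U\rangle\in\mathcal D$ for which $B$ is a $\xi$-box contained in $U$. The closed sets
$$\overline{\{w:\langle\xi,w,U\rangle\in\mathcal D_B\text{ for some }\xi\ge\nu\text{ and some }U\}},\qquad\nu<\omega_1,$$
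decrease, so by (H) they are eventually equal to a set $Z_B$. If $B\in M$, this happens at some $\nu<\delta$. Let $\mathcal D^*\in M$ consist of those $\langle\xi,w,U\rangle\in\mathcal D$ such that $w\in Z_B$ whenever the triple lies in $\mathcal D_B$. All $\delta$-boxes are in $M$, so $\langle\delta,z,V\rangle\in\mathcal D^*$.

Apply (b) to $\mathcal D^*$ with $\gamma=\omega_1$. We get $\langle\xi,w,U\rangle\in\mathcal D^*\cap M$ with $w\in V$, and a $\xi$-box $B$ with $z\in B\subset U$. Then $w\in Z_B$. As $w\in M$, there is a $\delta$-box $B_1$ with $w\in B_1\subset V$. By the definition of $Z_B$ and elementarity, there is $\langle\delta',z',V'\rangle\in\mathcal D_B\cap M$ such that $z'\in B_1$ and $B_1$ is a $\delta'$-box. Now $F_{\delta'}(z)\subset B\subset V'$ and $F_{\delta'}(z')\subset B_1\subset V$.
\end{proof}

We now select the points from which a discrete subspace will be extracted. First fix a sequence $(z_\alpha,V_\alpha)_{\alpha<\omega_1}$ according to three cases.

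\medskip\noindent
\underline{\it Case 1.} {\it A $\gamma$-separated sequence exists for some $\gamma<\omega_1$.} Take such a sequence.

\smallskip\noindent
\underline{\it Case 2.} {\it Case 1 fails, but an $\omega_1$-separated sequence exists.} Take such a sequence.

\smallskip\noindent
\underline{\it Case 3.} {\it No $\omega_1$-separated sequence exists.} Let $V_\alpha=K$, and use (H) to pick $z_\alpha$ with $|F_\alpha(z_\alpha)|>1$.

\medskip
For each $\alpha$ there is $f_\alpha\in\A$ such that $\Max_\alpha(f_\alpha,z_\alpha)$ is a proper subset of $F_\alpha(z_\alpha)$ and lies in $V_\alpha$. Indeed, the function defining $V_\alpha$ works unless it is constant on $F_\alpha(z_\alpha)$. In that event $F_\alpha(z_\alpha)\subset V_\alpha$, and any coordinate that is not constant on $F_\alpha(z_\alpha)$ works. Since $F_\alpha(z_\alpha)$ is connected, we can pick a point $y_\alpha\in F_\alpha(z_\alpha)$ and an open set $U_\alpha$ with
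$$y_\alpha\in U_\alpha\subset\overline{U_\alpha}\subset V_\alpha\setminus\Max_\alpha(f_\alpha,z_\alpha).$$

Let $E\subset\omega_1$ be a closed unbounded set of heights of models that contain the sequence $(z_\alpha,V_\alpha)$. In Case 1 we also require $\min E>\gamma$. Since $F_\xi(y_\alpha)=F_\xi(z_\alpha)$ for $\xi\le\alpha$, Lemma \ref{lem:separated} and the definition of separation give the following for $\xi\in E$ and $\xi\le\alpha<\beta$.
\begin{description}
\item[{\rm S1}] In Cases 1 and 2, if $F_\xi(y_\beta)\subset V_\alpha$, then $F_\xi(y_\alpha)\cap V_\beta=\emptyset$.
\item[{\rm S2}] In Case 1, if $F_\alpha(y_\beta)\subset V_\alpha$, then $F_\xi(y_\alpha)\cap V_\alpha\cap V_\beta=\emptyset$.
\end{description}

Let $\PP$ consist of all pairs $\langle S,a\rangle$ of finite sets $S\subset E$ and $a\subset\omega_1$ that satisfy the following for some $f\in\A$, called a {\it witness}.
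\begin{description}
\item[{\rm P1}] $y_\alpha\notin U_\beta$ for distinct $\alpha,\beta\in a$.
\item[{\rm P2}] If $\xi\in S$ and $\alpha,\beta\in a\setminus\xi$, then $\Max_\xi(f,y_\alpha)\subset V_\alpha\setminus\overline{U_\beta}$.
\item[{\rm P3}] If $\xi\le\zeta$ are in $S$, $\alpha,\beta\in a\setminus\zeta$, and $x\in\Max_\xi(f,y_\alpha)$, then
$$F_\zeta(x)\cap\overline{U_\beta}\subset\bigcup\{V_c:\zeta\le c<\omega_1,\ \Max_\zeta(f,y_c)\subset V_\alpha\}.$$
\end{description}
In P2 and P3 we allow $\alpha=\beta$. A condition is strengthened by enlarging its two sets.

When we amalgamate a condition with a copy of it, P2 will keep the original points out of the copied neighborhoods. In Cases 1 and 2, P3 will keep the copied points out of the original neighborhoods.

\begin{lem}\label{lem:amalgam}
Let $M$ be a model of height $\delta$ that contains $\PP$, $E$, and the sequences chosen above. Suppose that $D\in M$, $r=\langle S,a\rangle\in D\subset\PP$, and $\delta\in S$. Then $r$ is compatible with an element of $D\cap M$.
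\end{lem}
\begin{proof}
We first record a finite amount of information about $r$. Fix a witness $f$ with $|f|\le1$. For $\zeta\in S$ put
$$R_\zeta=\bigcup\{\overline{U_\beta}:\beta\in a\setminus\zeta\}.$$
Let $\zeta\in S$ and $\alpha\in a\setminus\zeta$, and let $Y$ be the union of the sets $\Max_\xi(f,y_\alpha)$ over $\xi\in S$ with $\xi\le\zeta$. The sets $Y$ and $R_\zeta\cap\bigcup_{x\in Y}F_\zeta(x)$ are compact. By P3, the latter is covered by $\{V_c:c\in C(\zeta,\alpha)\}$ for a finite set $C(\zeta,\alpha)\subset\omega_1\setminus\zeta$ whose elements satisfy $\Max_\zeta(f,y_c)\subset V_\alpha$. By Lemma \ref{lem:pull} we may arrange that
$$C(\zeta,\alpha)\subset\delta\quad\text{whenever }\zeta<\delta.$$
By compactness again, there is a finite union $Q(\zeta,\alpha)\supset Y$ of $\zeta$-boxes such that
\begin{equation}\label{eq:cover}
Q(\zeta,\alpha)\cap R_\zeta\subset\bigcup\{V_c:c\in C(\zeta,\alpha)\}.
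\end{equation}
For $\xi\in S$ and $\alpha\in a\setminus\xi$ define the open set
$$O(\xi,\alpha)=(V_\alpha\setminus R_\xi)\cap\bigcap\{Q(\zeta,\alpha):\zeta\in S,\ \xi\le\zeta\le\alpha\}.$$
Make a finite list, with repetitions allowed, of the following triples, which we call {\it tests}:
\begin{itemize}
\item $\langle\xi,\alpha,O(\xi,\alpha)\rangle$ for $\xi\in S$ and $\alpha\in a\setminus\xi$;
\item $\langle\xi,c,V_\alpha\rangle$ for $\xi\in S$, $\alpha\in a\setminus\xi$ and $c\in C(\xi,\alpha)$;
\item $\langle\delta,\delta,K\rangle$.
\end{itemize}
Every test $\langle\xi,c,O\rangle$ satisfies $\Max_\xi(f,y_c)\subset O$. Hence there is a rational $\rho\in(0,1)$ such that, for every test,
\begin{equation}\label{eq:margin}
\{x\in F_\xi(y_c):f(x)\ge f^\xi(y_c)-\rho\}\subset O.
\end{equation}
Put $\lambda=\rho/8$ and $\eta=\lambda^3$.

Call a test {\it low} if $\xi\le\delta$, and let $n$ be the number of low tests. For a low test $\tau=\langle\xi,c,O\rangle$ pick $w_\tau\in\Max_\xi(f,y_c)$ and a rational $q_\tau$ with $f(w_\tau)<q_\tau<f(w_\tau)+\eta/n$. By \eqref{eq:margin} there is a $\xi$-box $B_\tau$ such that
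\begin{equation}\label{eq:box}
\begin{gathered}
w_\tau\in F_\xi(y_c)\subset B_\tau,\qquad f(w_\tau)>q_\tau-\eta/n,\\
f<q_\tau\text{ on }B_\tau,\qquad B_\tau\cap\{f>q_\tau-\rho\}\subset O.
\end{gathered}
\end{equation}
We replace the tuple $(w_\tau)$ by a single point. Summing over the low tests, put
$$z=\frac1n\sum w_\tau,\qquad q=\frac1n\Big(\sum q_\tau-\eta\Big).$$
Then $f(z)>q$, and the test $\langle\delta,\delta,K\rangle$ ensures that $|F_\delta(z)|>1$. So $\langle\delta,z,\{f>q\}\rangle$ is admissible. The following immediate observation recovers information on a tuple from its average.
\begin{description}
\item[($*$)] Suppose that $\varphi$ is affine, and that $\varphi<q_\tau$ on $B_\tau$ and $u_\tau\in B_\tau$ for all low $\tau$. If $\varphi(\frac1n\sum u_\tau)>q$, then $\varphi(u_\tau)>q_\tau-\eta$ for all low $\tau$.
\end{description}

Next we copy this information into $M$. Let $J$ be the union of $S$, $a$, and all the sets $C(\zeta,\alpha)$. Fix $\nu\in E\cap\delta$ above all elements of $J\cap\delta$, so large that every $B_\tau$ is a $\nu$-box and every $Q(\zeta,\alpha)$ with $\zeta\le\delta$ is a finite union of $\nu$-boxes. A {\it copy} consists of
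\begin{itemize}
\item a strictly increasing map $c\mapsto c'$ of $J$ into $\omega_1$ that fixes $J\cap\delta$ pointwise, has $\delta'>\nu$, and takes $r$ to a condition $r'=\langle S',a'\rangle\in D$;
\item a function $f'\in\A$ with $|f'|\le1$, and points $w'_\tau$ for the low tests;
\item finite unions $Q'(\zeta',\alpha')$ of $\zeta'$-boxes, with $Q'(\zeta',\alpha')=Q(\zeta,\alpha)$ whenever $\zeta\le\delta$.
\end{itemize}
We put $C'(\zeta',\alpha')=\{c':c\in C(\zeta,\alpha)\}$. The sets $R'_{\zeta'}$ and $O'(\xi',\alpha')$, the point $z'$, and the test $\langle\xi',c',O'\rangle$ corresponding to each test $\langle\xi,c,O\rangle$ are defined from the primed objects by the formulas above. We require of a copy that \eqref{eq:cover}, \eqref{eq:margin} and \eqref{eq:box} hold for the primed objects, with the same $\rho$, $\eta$, $q_\tau$ and $B_\tau$.

If we enumerate $J$ and the tests by natural numbers, all parameters in this definition lie in $M$. The original objects form a copy. So the set of triples $\langle\delta',z',\{f'>q\}\rangle$ arising from copies belongs to $M$ and contains $\langle\delta,z,\{f>q\}\rangle$, and all its members are admissible. By Lemma \ref{lem:reflect} we can fix a copy in $M$ such that $f'>q$ on $F_{\delta'}(z)$ and, in addition,
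\begin{itemize}
\item in Case 2, some $v\in F_\nu(z')$ has $f'(v)>q$ and $f(v)>q$;
\item in Case 3, $f>q$ on $F_{\delta'}(z')$.
\end{itemize}
In Case 3 we put $v=z'$, which then has the property stated for Case 2. All primed ordinals are below $\delta$, and $f'\in\A_\delta$. We will show that $\langle S\cup S',a\cup a'\rangle\in\PP$.

Since $\delta'\in E$, Lemma \ref{lem:model}(d) gives $h\in\A_{\delta'}$ with $-2\le h\le f'$ and $h(z)>q$. By ($*$),
\begin{equation}\label{eq:near}
f'(w_\tau)\ge h(w_\tau)>q_\tau-\eta\quad\text{for every low }\tau.
\end{equation}

\medskip\noindent
{\it Claim 1. Let $\tau=\langle\xi,c,O\rangle$ be a low test. If $x\in B_\tau$ and $h(x)>q_\tau-\rho$, then $F_{\delta'}(x)\subset O'$.}

\smallskip\noindent
The set $F_{\delta'}(x)$ lies in $B_\tau$, and $h$ is constant on it. Hence $f'>q_\tau-\rho$ there, and the primed form of \eqref{eq:box} proves the claim.

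\medskip
When $\xi=\delta$ we may take $x=w_\tau\in F_\delta(y_c)$ in Claim 1. For $\alpha\in a\setminus\delta$ this gives
\begin{equation}\label{eq:forward}
F_{\delta'}(y_\alpha)\cap R'_{\delta'}=\emptyset,\qquad F_{\delta'}(y_c)\subset V_{\alpha'}\ \text{ for }c\in C(\delta,\alpha).
\end{equation}
Also, $Q(\delta,\alpha)=Q'(\delta',\alpha')$ is a union of $\delta'$-boxes and contains $\Max_{\delta'}(f',y_{\alpha'})$. Therefore
\begin{equation}\label{eq:inQ}
F_{\delta'}(y_{\alpha'})\subset Q(\delta,\alpha).
\end{equation}

\medskip\noindent
{\it Claim 2. $F_{\delta'}(y_{\alpha'})\cap R_\delta=\emptyset$ for every $\alpha\in a\setminus\delta$.}

\smallskip\noindent
In Cases 1 and 2, S1 and \eqref{eq:forward} show that $F_{\delta'}(y_{\alpha'})$ misses $V_c$ for all $c\in C(\delta,\alpha)$. The claim then follows from \eqref{eq:cover} and \eqref{eq:inQ}. In Case 3, let $\tau=\langle\delta,\alpha,O(\delta,\alpha)\rangle$ and $x\in F_{\delta'}(y_{\alpha'})\subset B_\tau$. If we replace $w'_\tau$ by $x$ in the average that defines $z'$, we get a point of $F_{\delta'}(z')$, where $f>q$. By ($*$) and \eqref{eq:box}, $x\in O(\delta,\alpha)$, so $x\notin R_\delta$. The claim is proved.

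\medskip
Claim 2 and \eqref{eq:forward} give P1 for $a\cup a'$. Our witness for P2 and P3 will be
$$g=f'+\lambda f+\lambda^2h.$$

\medskip\noindent
{\it Claim 3. Let $\tau=\langle\xi,c,O\rangle$ be a test.
\begin{enumerate}
\item[(i)] $\Max_{\xi'}(g,y_{c'})\subset O'$.
\item[(ii)] If $\xi\ge\delta$, then $\Max_\xi(g,y_c)\subset O$.
\item[(iii)] If $\zeta=\xi<\delta$, or if $\delta'\le\zeta<\delta=\xi$, then every $x\in\Max_\zeta(g,y_c)$ satisfies $x\in O$ and $F_{\delta'}(x)\subset O'$.
\end{enumerate}}

\smallskip\noindent
Since $|g-f'|\le2\lambda<\rho/2$, item (i) follows from the primed form of \eqref{eq:margin}. In (ii), both $f'$ and $h$ are constant on $F_\xi(y_c)$, so $g$ and $f$ attain their maxima there at the same points. In (iii) we have $w_\tau\in F_\zeta(y_c)\subset B_\tau$. From $g(x)\ge g(w_\tau)$, \eqref{eq:box} and \eqref{eq:near} we get
$$(q_\tau-f'(x))+\lambda(q_\tau-f(x))+\lambda^2(q_\tau-h(x))<(1+\lambda+\lambda^2)\eta<2\lambda^3.$$
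All three summands are positive, so both $f(x)$ and $h(x)$ exceed $q_\tau-2\lambda>q_\tau-\rho$. Now \eqref{eq:box} and Claim 1 give (iii).

\medskip\noindent
{\it Claim 4. If $\xi\in S\cap\delta$ and $\alpha\in a\setminus\delta$, then $\Max_\xi(g,y_{\alpha'})\cap R_\delta=\emptyset$.}

\smallskip\noindent
Let $x\in\Max_\xi(g,y_{\alpha'})$. Consider Case 1 first. By Claim 3(i), $x\in V_{\alpha'}\cap Q(\delta,\alpha)$. For $c\in C(\delta,\alpha)$ we have $\delta'\le\alpha'<c$, and $F_{\alpha'}(y_c)\subset V_{\alpha'}$ by \eqref{eq:forward}. So $x\notin V_c$ by S2. Hence $x\notin R_\delta$ by \eqref{eq:cover}.

In Cases 2 and 3, use Lemma \ref{lem:model}(c) at the height $\nu$ to write $v=\frac1n\sum v_\sigma$, where $\sigma$ runs over the low tests and $v_\sigma\in F_\nu(w'_\sigma)\subset B_\sigma$. Let $\tau=\langle\xi,\alpha,O(\xi,\alpha)\rangle$. By ($*$), both $f'(v_\tau)$ and $f(v_\tau)$ exceed $q_\tau-\eta$. As $\xi<\nu$, the points $x$ and $v_\tau$ both lie in $F_\xi(y_{\alpha'})\subset B_\tau$. From $g(x)\ge g(v_\tau)$ and $-2\le h\le1$ we get
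$$(q_\tau-f'(x))+\lambda(q_\tau-f(x))<(1+\lambda)\eta+3\lambda^2<4\lambda^2.$$
Thus $f(x)>q_\tau-\rho$, and $x\in O(\xi,\alpha)$ by \eqref{eq:box}. This set misses $R_\delta$, which proves the claim.

\medskip
It remains to verify P2 and P3. Call an element of $S\cup S'$ {\it common} if it lies in $S\cap\delta$, and {\it new} if it lies in $S'\setminus\delta'$. For $\zeta\in S\cup S'$, the union of the sets $\overline{U_\beta}$ over $\beta\in(a\cup a')\setminus\zeta$ equals
$$
\begin{cases}
R_\zeta\cup R'_\zeta=R_\delta\cup R'_\zeta&\text{if $\zeta$ is common},\\
R_\delta\cup R'_\zeta&\text{if $\zeta$ is new},\\
R_\zeta&\text{if }\zeta\ge\delta.
\end{cases}
$$
Put $\bar\zeta=\delta$ if $\zeta$ is new, and $\bar\zeta=\zeta$ otherwise. Recall that for common $\zeta$ we have $Q'(\zeta,\alpha')=Q(\zeta,\alpha)$ and $C'(\zeta,\alpha')=C(\zeta,\alpha)$.

\smallskip
First let $\alpha\in a$. Take $\xi\le\zeta\le\alpha$ with $\xi,\zeta\in S\cup S'$, and let $x\in\Max_\xi(g,y_\alpha)$. Note that $\bar\xi\le\bar\zeta\le\alpha$. Claim 3(ii),(iii), applied to the test $\langle\bar\xi,\alpha,O(\bar\xi,\alpha)\rangle$, gives $x\in O(\bar\xi,\alpha)$. It also shows that $F_{\delta'}(x)$ misses $R'_\xi$ if $\xi<\delta$. This proves P2.

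By the same claim, $\Max_\zeta(g,y_c)\subset V_\alpha$ for all $c\in C(\bar\zeta,\alpha)$, so these sets $V_c$ may be used in P3. The set $Q(\bar\zeta,\alpha)$ is a union of $\zeta$-boxes and contains $x$, so it contains $F_\zeta(x)$. By \eqref{eq:cover}, these $V_c$ cover $F_\zeta(x)\cap R_{\bar\zeta}$. If $\zeta$ is common, they also cover $F_\zeta(x)\cap R'_\zeta$, by the primed form of \eqref{eq:cover}. If $\zeta$ is new, then $F_\zeta(x)\cap R'_\zeta\subset F_{\delta'}(x)\cap R'_\xi=\emptyset$. This proves P3.

\smallskip
Now consider $\alpha'$, where $\alpha\in a\setminus\delta$. Take $\xi\le\zeta\le\alpha'$ with $\xi,\zeta\in S\cup S'$, and let $x\in\Max_\xi(g,y_{\alpha'})$. Then $\xi,\zeta\in S'$, and $x\in O'(\xi,\alpha')\subset V_{\alpha'}\setminus R'_\xi$ by Claim 3(i). Moreover $x\notin R_\delta$, by Claim 4 if $\xi$ is common and by Claim 2 if $\xi$ is new. This proves P2.

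We have $F_\zeta(x)\subset Q'(\zeta,\alpha')$, so $F_\zeta(x)\cap R'_\zeta$ is covered by the sets $V_c$ with $c\in C'(\zeta,\alpha')$. By Claim 3(i) these sets may be used in P3. If $\zeta$ is common, they also cover $F_\zeta(x)\cap R_\zeta$, by \eqref{eq:cover}. Suppose that $\zeta$ is new. Then $x\in Q(\delta,\alpha)$: this follows from $x\in O'(\xi,\alpha')$ if $\xi$ is common, and from \eqref{eq:inQ} if $\xi$ is new. Hence $F_\zeta(x)\subset Q(\delta,\alpha)$, and $F_\zeta(x)\cap R_\delta$ is covered by the sets $V_c$ with $c\in C(\delta,\alpha)$. These too may be used in P3, because $c\ge\delta>\zeta$ and $F_\zeta(y_c)\subset V_{\alpha'}$ by \eqref{eq:forward}.

Thus $\langle S\cup S',a\cup a'\rangle$ is a common extension of $r$ and $r'$.
\end{proof}

The main theorem can now be proved.

\begin{thm}\label{thm:main}
Assume PFA. For a compact convex subset $X$ of a locally convex space the following are equivalent:
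\begin{enumerate}
\item $X$ is metrizable;
\item $X$ is perfectly normal;
\item $X$ is hereditarily normal.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (1) implies (3), and (3) implies (2) by Lemma \ref{lem:cone}. Suppose that $X$ is perfectly normal and not metrizable. The continuous affine functions $X\to[0,1]$ separate points, but no countable family of them does. So we can choose such functions $\varphi_\xi$, $\xi<\omega_1$, each of which separates two points that the earlier ones do not. The image $K$ of $X$ under $(\varphi_\xi)_{\xi<\omega_1}$ satisfies (H). Define $\PP$ as above.

Let $M$ be a model of height $\delta$ that contains the objects listed in Lemma \ref{lem:amalgam}. Then $\delta\in E$, and by that lemma every condition $\langle S,a\rangle$ with $\delta\in S$ is $(M,\PP)$-generic. If $\langle S,a\rangle\in\PP\cap M$, then $\langle S\cup\{\delta\},a\rangle$ is a condition with the same witness. Hence $\PP$ is proper.

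Fix one such $M$. The pair $r_0=\langle\{\delta\},\{\delta\}\rangle$ is a condition with witness $f_\delta$, where P3 is satisfied with $c=\delta$. Let $G\ni r_0$ be a generic filter, and let $A_G$ be the union of the second entries of its elements. Since $r_0$ is $(M,\PP)$-generic, $M[G]\cap\omega_1=\delta$. The set $A_G$ belongs to $M[G]$ and contains $\delta$, so it is unbounded in $\omega_1$. Therefore the sets $\{\langle S,a\rangle\in\PP:a\not\subset\xi\}$, $\xi<\omega_1$, are dense below $r_0$.

By PFA some filter meets all these sets. The union $A$ of the second entries of its elements is uncountable, and $\{y_\alpha:\alpha\in A\}$ is an uncountable discrete subspace of $K$ by P1. This contradicts (H).
\end{proof}

Under PFA a compactum without uncountable discrete subspaces is perfectly normal \cite{Sze}. This gives another form of the theorem.

\begin{cor}\label{cor:spread}
Assume PFA. Every nonmetrizable compact convex set has an uncountable discrete subspace. In particular, every hereditarily separable compact convex set is metrizable.
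\end{cor}

Together with the simplex of Lopez-Abad and Todorcevic \cite{LT}, Theorem \ref{thm:main} yields the following.

\begin{cor}\label{cor:independent}
If ZFC is consistent with a supercompact cardinal, then the statement ``every perfectly normal compact convex set is metrizable'' is independent of ZFC.
\end{cor}

We do not know whether Martin's Axiom with $\neg$CH suffices for Theorem \ref{thm:main}. By \cite{Kun}, it does not suffice for the corresponding statement about locally connected compacta.

\end{document}
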